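\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cl}[lemma]{Claim}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newcommand{\LL}{\mathcal L}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Curr}{\mathrm{Curr}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\br}{\mathbb R}
\newcommand{\bh}{\mathbb H}
\newcommand{\eps}{\epsilon}

\title{Continuity of length on compactified deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider the discrete faithful representations of a torsion-free hyperbolic group into a Lie group of rank one, together with its small actions on $\br$-trees. We prove that length is jointly continuous in the action and in a geodesic current, even when the actions degenerate. This gives a double limit theorem for all such groups in every dimension. We also extend Brock's continuity theorem for Thurston's length function to $3$-manifolds with compressible boundary. The underlying result is that marked length spectra which converge pointwise converge uniformly with respect to word length.
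\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The convergence theorems for Kleinian groups are stated in terms of lengths of curves, and the curves change along the sequence. A fixed element $g$ has a length $\ell_\rho(g)$ which depends continuously on the representation $\rho$. What one needs, however, is the behaviour of $\ell_{\rho_n}(g_n)$ when $\rho_n$ converges or degenerates and $g_n$ becomes longer and longer. For arbitrary representations there is no continuity of this kind, because a long word can double back on itself at a scale which is invisible in the limit. The problem is whether discreteness and faithfulness rule this out.

For simple curves on an incompressible boundary of a hyperbolic $3$-manifold the answer is known. Brock \cite{Br} proved that Thurston's length function is jointly continuous in the representation and the measured lamination. For degenerating sequences, Otal \cite{Ot} compared lengths of laminations with lengths in the limiting $\br$-tree, in his proof of Thurston's double limit theorem \cite{Th}. Kim, Lecuire and Ohshika \cite{KLO} extended the double limit theorem to compressible boundaries; see \cite{Le} for a survey.

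For arbitrary curves and groups, laminations are replaced by the geodesic currents of Bonahon \cite{Bo1,Bo2}. A jointly continuous pairing between $\br$-trees and currents is known for surface groups, by \cite{Bo1} and Skora's theorem \cite{Sk}, and for very small actions of free groups, by Kapovich and Lustig \cite{KL}. There are also several results for a single action. Length extends continuously to currents for proper cocompact actions \cite{Bo2,EPS}, under a smoothing condition on surfaces \cite{MT}, and for actions with bounded backtracking \cite{CR}. According to \cite{CR}, Kapovich and Mart\'inez-Granado have shown that the last class contains the small actions of freely indecomposable hyperbolic groups. Minsky and Wang \cite{MW} study ending currents of a single discrete action.

These methods do not reach the boundary of a general deformation space. A discrete action with bounded backtracking is convex cocompact, and in high dimensions even Cannon--Thurston maps can fail to exist \cite{Du}. As far as we know, joint continuity has remained open for small actions of general hyperbolic groups, and for non-simple currents already on the space of Kleinian surface groups in $\bh^3$. We prove it for all torsion-free hyperbolic groups in all dimensions.

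To state the result, let $G$ be a finitely generated group. An isometric action of $G$ has the {\em length function} $\ell(g)=\lim d(o,g^ko)/k$. Fix numbers $D,\beta\geq1$ and an acylindrical action of a group $G'$ on a geodesic Gromov hyperbolic space $Y$. We consider three types of actions of $G$:
\begin{itemize}
\item[(a)] faithful discrete actions on complete simply connected Riemannian manifolds of dimension at most $D$ with curvature in $[-\beta^2,-1]$;
\item[(b)] if $G$ is hyperbolic, {\em small} actions on $\br$-trees, that is, actions with finite or virtually cyclic arc stabilisers;
\item[(c)] actions on $Y$ through injective homomorphisms $G\to G'$.
\end{itemize}
Let $\LL_0(G)$ be the set of functions $t\ell$, where $0\leq t\leq1$ and $\ell$ comes from one of these actions. Let $\LL(G)$ be its closure under pointwise convergence. For suitable $D$ and $\beta$, it contains the length functions of all discrete faithful representations into the isometry group of a given real, complex, quaternionic or octonionic hyperbolic space, and all their Morgan--Shalen limits. We write $\Curr(G)$ for the space of currents and $\eta_g$ for the current of $g$. The main theorem is as follows.

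\begin{thm}\label{main}
Let $G$ be a non-elementary torsion-free hyperbolic group. There is a unique continuous function
$$\LL(G)\times\Curr(G)\longrightarrow[0,\infty),\qquad (f,\mu)\longmapsto f(\mu),$$
which is linear in $\mu$ and satisfies $f(\eta_g)=f(g)$ for all $g\neq 1$.
\end{thm}

Call a current {\em binding} if it has positive length in every small action on an $\br$-tree without a global fixed point. For a closed surface group, this means that it has positive intersection number with every non-zero measured lamination. The sum of two laminations which fill the surface is an example. Thus part (i) below is a double limit theorem for hyperbolic groups.

\begin{thm}\label{double}
Let $G$ be as in Theorem \ref{main}. The binding currents form an open dense subset of $\Curr(G)$, and the following hold.
\begin{itemize}
\item[(i)] Let $X$ be a negatively curved symmetric space, and let $\rho_n:G\to\mathrm{Isom}(X)$ be discrete and faithful. Suppose that $\mu_n$ converges to a binding current $\mu$ and that $\ell_{\rho_n}(\mu_n)$ is bounded. After conjugation, a subsequence converges to a discrete faithful representation $\rho$, and along it $\ell_{\rho_n}(\mu_n)\to\ell_\rho(\mu)$.
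\item[(ii)] The group $\Out(G)$ acts properly discontinuously on the set of binding currents.
\end{itemize}
\end{thm}

The method also removes the incompressibility assumption from Brock's theorem. Let $M$ be a compact orientable $3$-manifold whose interior admits a complete hyperbolic metric. Let $\ML(\partial M)$ be the space of measured laminations on the boundary components of genus at least two. We denote by $\mathcal O(M)$ the set of those $\lambda$ for which there are a neighbourhood $U$ of $\lambda$ and $\eta>0$ such that $i(\lambda',m)>\eta$ for all $\lambda'\in U$ and all meridians $m$. This open set contains all doubly incompressible laminations. It is the whole space when $\partial M$ is incompressible.

\begin{thm}\label{compressible}
The length $f(\sum w_i\gamma_i)=\sum w_if(\gamma_i)$ of weighted multi-curves extends to a continuous function on $\LL(\pi_1(M))\times\mathcal O(M)$.
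\end{thm}

Some restriction on the lamination is necessary. By twisting a meridian along an essential annulus, one obtains weighted curves of length zero which converge to the boundary of the annulus.

The joint continuity in Theorems \ref{main} and \ref{compressible} is derived from the next statement, in which $G$ need not be hyperbolic. We write $|g|$ for the word length and $\|g\|=\lim|g^k|/k$.

\begin{thm}\label{uniform}
Let $G$ be a finitely generated group whose finite subgroups have bounded order. Suppose that $f_n\in\LL(G)$ converges pointwise to $f$. Then for every $\eps>0$ and all sufficiently large $n$,
$$|f_n(g)-f(g)|\leq\eps\|g\|\qquad\text{for all }g\in G.$$
\end{thm}

By Selberg's lemma, this applies to every algebraically convergent sequence of discrete faithful representations of a finitely generated group into $\mathrm{Isom}(\bh^D)$.

The strategy comes from \cite[Sections 5 and 6]{KLO}. There, a curve which is much longer than its geodesic representative is shown to run back along itself. Recurrence along the two strands produces isometries which almost agree on a long segment, and discreteness forces an exact relation in the group. In \cite{KLO} the long segments come from train tracks realised in a limiting tree, and the relation yields a compressing disc. We apply the idea to an arbitrary geodesic word in a single action, with constants which do not depend on the action. The two strands are joined by a ladder of nested subwords. Discreteness limits the number of group elements which these subwords can represent, whereas nested subwords of a geodesic are all distinct. It follows that displacement is almost additive along the word, beyond a scale which is the same for all actions. No realisation of laminations and no structure theory of $\br$-trees is needed.

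The conclusion of Theorem \ref{uniform} fails on the full representation variety. Send the generators $a,b$ of a free group to $\mathrm{diag}(2,1/2)$ and to the rotation matrix of angle $\theta$. Then $a^kb$ has trace $(2^k+2^{-k})\cos\theta$. Its length is zero for $\theta=\pi/2$, but is asymptotic to $2k\log2$ for every other nearby $\theta$.

\medskip
\noindent{\bf Plan of the paper:}

Section \ref{pre} contains the background. In Section \ref{small} we isolate the property which the actions (a), (b) and (c) have in common.

In Section \ref{cancel} we show that a broken geodesic can lose much length only if two of its sides run in opposite directions for a long time. In Section \ref{ladders} we exclude this and obtain the additivity estimate, Proposition \ref{additive}.

In Section \ref{flow} we use the estimate to approximate lengths by integrals over a flow space. The four theorems are proved in Section \ref{conclusion}.

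\section{Preliminaries}\label{pre}

Throughout the paper, $G$ has a finite symmetric generating set $S$, and its finite subgroups have order at most $N_0$.

\subsection{Hyperbolic spaces}
We put $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$. A geodesic space is $\delta$-hyperbolic if
$$(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$$
for all $x,y,z,w$. An isometry is {\em loxodromic} if it has positive length. The following two lemmas are standard.

\begin{lemma}\label{basic}
Suppose that $X$ is $1$-hyperbolic.
\begin{itemize}
\item[(1)] If $z\in[p,q]$ and $d(p,z)=(x|q)_p$, then $d(x,z)\leq(p|q)_x+2$.
\item[(2)] If $(z_{i-1}|z_{i+1})_{z_i}\leq H$ and $d(z_i,z_{i+1})>2H+2$ for all $i$, then
$$d(z_0,z_m)\geq\sum_{i<m}d(z_i,z_{i+1})-2m(H+1).$$
\end{itemize}
\end{lemma}

\begin{proof}
Hyperbolicity says that $d(x,z)+d(p,q)$ exceeds the larger of $d(x,p)+d(z,q)$ and $d(x,q)+d(z,p)$ by at most $2$. Both equal $(p|q)_x+d(p,q)$, which proves (1).

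For (2), it suffices to show that $(z_0|z_{i+1})_{z_i}\leq H+1$ for all $i$. This inequality for $i-1$ gives $(z_0|z_{i-1})_{z_i}>H+1$. Since $(z_{i-1}|z_{i+1})_{z_i}\leq H$, hyperbolicity then gives it for $i$.
\end{proof}

\begin{lemma}\label{translate}
For a $\delta$-hyperbolic space there are $\eta,R_0\geq0$, depending only on $\delta$, with the following property. Let $\sigma:[-R,R]\to X$ be a geodesic with $R\geq20(s+R_0)$. If an isometry $w$ moves both ends of $\sigma$ by at most $s$, then there is $\theta(w)$, with $|\theta(w)|\leq s+R_0$, such that
$$d(w\sigma(t),\sigma(t+\theta(w)))\leq\eta\qquad(|t|\leq R/2).$$
Hence the commutator of two such isometries moves $\sigma(t)$ by at most $4\eta$ for $|t|\leq R/4$.

In an $\br$-tree one can take $\eta=R_0=0$. In a $\mathrm{CAT}(-1)$ space one can take any $\eta>0$, with $R_0$ depending on $\eta$.
\end{lemma}

\begin{proof}
By thinness of quadrilaterals, $w\sigma(t)$ lies within $\eta/20$ of a point $\sigma(\phi(t))$ for $|t|\leq R/2$. The distance is zero in a tree and exponentially small in $R_0$ in a $\mathrm{CAT}(-1)$ space. The map $\phi$ preserves distances up to $\eta/10$. Measuring from $\sigma(-R)$ gives $|\phi(t)-t|\leq s+\eta/20$. So $\phi$ is close to a translation and not to a reflection. The last assertion follows because translations commute. Compare the proof of \cite[Theorem 10.24]{Ka}.
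\end{proof}

\subsection{Length functions and $\br$-trees}
The size of an action is controlled by finitely many lengths \cite[Theorem 1.4]{BF}.

\begin{thA}[Breuillard--Fujiwara]
There is an absolute constant $K_0$ such that every action of $G$ on a $\delta$-hyperbolic space satisfies
$$\inf_x\max_{s\in S}d(x,sx)\leq\max_{g\in S\cup S^2}\ell(g)+K_0\delta.$$
\end{thA}

We also use the usual compactness theorem \cite{MS,CM,Be,Pa,Pa2}.

\begin{thB}
Let $G$ be non-elementary, torsion-free and hyperbolic. Let $f\neq0$ be the pointwise limit of $t_n\ell_n$, where either each $\ell_n$ is of type {\rm(b)}, or each is of type {\rm(a)} or {\rm(c)} and $t_n\to0$. Then $f$ is the length function of a small action on an $\br$-tree without a global fixed point.
\end{thB}

The tree is an ultralimit of the rescaled spaces. In the generality stated here, its smallness can be read from the proof of Proposition \ref{examples}: finitely many elements which fix an arc in the limit almost fix a long segment for large $n$, and so lie in a cyclic group.

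\subsection{Geodesic currents}\label{currents}
Let $G$ be as in Theorem \ref{main}. A {\em current} is a $G$-invariant and flip-invariant Radon measure on the space $\partial^2G$ of ordered pairs of distinct boundary points. We give $\Curr(G)$ the weak-$*$ topology. The multiples of the currents $\eta_g$ are dense \cite[Theorem 7]{Bo2}.

Mineyev \cite[Theorem 60]{Mi} constructed a proper metric space $Z\cong\partial^2G\times\br$ on which $G$ acts properly, cocompactly and isometrically. The action commutes with the translation flow $\varphi_t$, and $d(\varphi_sv,\varphi_tv)=|s-t|$. A current $\mu$ determines a finite measure $\hat\mu$ on $Z/G$, locally equal to $\mu\times dt$, and $\hat\mu$ depends linearly and continuously on $\mu$. The measure $\hat\eta_g$ is the average of the arc length measures on the closed orbits of $g$ and $g^{-1}$.

\subsection{Laminations on compressible surfaces}\label{laminations}
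A {\em meridian} is an essential simple closed curve on $\partial M$ which bounds a disc in $M$. A measured lamination is {\em doubly incompressible} if its intersection numbers with the boundaries of essential discs, annuli and M\"obius bands have a positive lower bound.

Such a lamination $\lambda$ lies in $\mathcal O(M)$. Otherwise there would be laminations $\lambda_n\to\lambda$ and meridians $m_n$ with $i(\lambda_n,m_n)\to0$. A Hausdorff limit of the $m_n$ would not cross $\lambda$. But this limit contains a homoclinic leaf, and every homoclinic leaf crosses $\lambda$ \cite[Lemmas 2.4 and 2.6]{KLO}.

We need the following weighted form of the loop theorem. A proof is given in the Appendix.

\begin{lemma}\label{loop}
Let $\lambda$ be a weighted multi-curve on $\partial M$. Suppose that a loop on $\partial M$ is essential in $\partial M$, is null-homotopic in $M$, and crosses $\lambda$ with total weight less than $\eta$. Then some meridian $m$ satisfies $i(m,\lambda)<\eta$.
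\end{lemma}

\subsection{Taut paths}
A {\em path} is a sequence $(g_i)$ in $G$ with $g_i^{-1}g_{i+1}\in S\cup\{1\}$. It is {\em $N$-taut} if there are no indices
$$i_1<\dots<i_N\leq j_N<\dots<j_1$$
for which the $N$ elements $g_{i_k}^{-1}g_{j_k}$ are all equal. A geodesic in the Cayley graph is $2$-taut, since $|g_i^{-1}g_j|=j-i$.

\section{Almost stabilisers of long segments}\label{small}

In this section we describe the only property of the actions which will be used in the main estimate. For an action of $G$ on $X$, put
$$A(x,y;r)=\{g\in G: d(x,gx)\leq r,\ d(y,gy)\leq r\}.$$
A subgroup $E$ is {\em almost malnormal} if $E\cap aEa^{-1}$ is finite for every $a\notin E$.

Let $\kappa\geq1$. We call the action {\em $\kappa$-small} if, whenever $r\geq1$ and $d(x,y)\geq\kappa r$, one of the following holds:
\begin{itemize}
\item $A(x,y;r)$ has at most $\kappa$ elements;
\item $A(x,y;r)$ lies in an almost malnormal subgroup $E$, and $E$ is virtually cyclic if it contains a loxodromic element.
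\end{itemize}
This property survives when the metric is multiplied by a number in $(0,1]$. An action with a base point $o$ is {\em normalised} if $X$ is $1$-hyperbolic and $d(o,so)\leq1$ for all $s\in S$.

\begin{prop}\label{examples}
There is $\kappa$ such that all actions of types {\rm(a)}, {\rm(b)} and {\rm(c)} are $\kappa$-small.
\end{prop}

\begin{proof}
Write $A=A(x,y;r)$, and let $\sigma:[-R,R]\to X$ be a geodesic from $x$ to $y$. The set $A$ is symmetric and contains $1$, and the elements of $A^j$ move $x$ and $y$ by at most $jr$. For any fixed $j$, Lemma \ref{translate} therefore applies to them once $\kappa$ is large.

\medskip
\underline{Types (a) and (b).}
Call a subgroup {\em elementary} if it contains no non-abelian free group. In both cases every infinite elementary subgroup lies in a unique maximal one. The latter is almost malnormal, and it is virtually cyclic if it contains a loxodromic element. For type (b) these are standard properties of hyperbolic groups; for type (a) see \cite{Bow}.

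Let $V_j$ be generated by the commutators of pairs of elements of $A^j$. Then $aV_ja^{-1}\subset V_{j+2}$ for $a\in A$. If $\kappa$ is large, $V_j$ is elementary for $j\leq2N_0+3$. Indeed, in type (b) it fixes an arc. In type (a) its generators move $\sigma(0)$ by less than the Margulis constant, which depends only on $D$ and $\beta$ \cite{BGS}.

Suppose that $V_j$ is infinite for some $j\leq2N_0+1$. Let $E$ be the maximal elementary subgroup containing $V_{j+2}$. For $a\in A$, the group $E\cap aEa^{-1}$ contains $aV_ja^{-1}$, so $a\in E$.

Otherwise $V_1\subset V_3\subset\dots\subset V_{2N_0+1}$ all have order at most $N_0$, and $V_j=V_{j+2}$ for some $j$. Then $V_j$ is a finite normal subgroup of $\langle A\rangle$ with abelian quotient. So $\langle A\rangle$ is elementary. Either it has at most $N_0$ elements, or it lies in an infinite maximal elementary subgroup.

\medskip
\underline{Type (c).}
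Let $Y$ be $\delta$-hyperbolic, and let $\eta$ be given by Lemma \ref{translate}. By acylindricity there are $R_1$ and $N_1$ such that at most $N_1$ elements of $G'$ move each of two given points at distance at least $R_1$ by at most $6\eta+2\delta$. We take $\kappa\geq\max\{N_1,4R_1\}$ and apply this to $\sigma(\pm R/4)$.

If $|\theta(h)|\leq5\eta+2\delta$ for every $h\in A$, then $A$ has at most $N_1$ elements. Otherwise some $h\in A$ is loxodromic, by Lemma \ref{basic}(2), suitably rescaled, applied to the orbit of $\sigma(0)$. Given $a\in A$, two of the commutators $ah^ia^{-1}h^{-i}$, $0\leq i\leq N_1$, must coincide. Thus $a$ commutes with a non-zero power of $h$. Hence $A$ lies in the commensurator of $\langle h\rangle$ in $G$, which is virtually cyclic and almost malnormal \cite[Lemma 6.5 and Corollary 6.6]{DGO}.
\end{proof}

\section{Locating the cancellation}\label{cancel}

Let $X$ be $1$-hyperbolic. We say that two oriented geodesic segments {\em cancel along length $H$} if they contain positively oriented unit speed subsegments $\tau,\tau':[0,H]\to X$ with
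$$d(\tau(t),\tau'(H-t))\leq31\qquad(0\leq t\leq H).$$

The next lemma replaces the Gauss--Bonnet argument of \cite{KLO}. It is related to Ol'shanskii's lemma on geodesic polygons \cite{Ol}. The point is that the loss per side does not grow with the number of sides.

\begin{lemma}\label{polygon}
Let $\sigma_k=[y_{k-1},y_k]$, $1\leq k\leq K$, be geodesic segments, no two of which cancel along length $H$. Then
$$d(y_0,y_K)\geq\sum_{k}|\sigma_k|-(6H+100)K.$$
\end{lemma}

\begin{proof}
Set $P=6H+100$. Consider all choices of indices $k_1<\dots<k_m$, where $m\geq0$, and of positively oriented subsegments $\tau_i=[p_i,q_i]\subset\sigma_{k_i}$. Put $q_0=y_0$, $p_{m+1}=y_K$ and $\gamma_i=d(q_i,p_{i+1})$. By compactness, some choice maximises
$$\Phi=\sum_{i=1}^m|\tau_i|-2\sum_{i=0}^m\gamma_i-Pm.$$
Taking all the segments in full gives the value $\sum|\sigma_k|-PK$. It therefore suffices to prove $d(y_0,y_K)\geq\Phi$ for the maximiser. This is clear if $m=0$.

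Deleting $\tau_i$ increases $\Phi$ by at least $P-3|\tau_i|$. Hence $|\tau_i|\geq P/3$.

Next let $t=(p_i|p_{i+1})_{q_i}$, and let $z\in\tau_i$ be at distance $t$ from $q_i$. By Lemma \ref{basic}(1), $d(z,p_{i+1})\leq\gamma_i-t+2$. Replacing $q_i$ by $z$ increases $\Phi$ by at least $t-4$. The same argument applies at the other end of $\tau_i$, so
\begin{equation}\label{corners}
(p_i|p_{i+1})_{q_i}\leq4,\qquad(q_{i-1}|q_i)_{p_i}\leq4\qquad(1\leq i\leq m).
\end{equation}

\begin{cl}
For $1\leq i<m$ we have $(p_i|q_{i+1})_{p_{i+1}}\leq H+9$.
\end{cl}

Write $p,q,p',q'$ for $p_i,q_i,p_{i+1},q_{i+1}$, and put $u=(p|q')_{p'}$. By (\ref{corners}), $(p|q)_{p'}\geq\gamma_i-4$ and $(q|q')_{p'}\leq4$. Hyperbolicity shows that $u\leq5$ or $\gamma_i\leq9$.

Assume that $\gamma_i\leq 9$, and let $0\leq t\leq u-9$. Take $y\in\tau_i$ at distance $t$ from $q$, and $y'\in\tau_{i+1}$ at distance $t$ from $p'$. Then
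$$(y|p)_{p'}\geq t-9,\qquad(p|q')_{p'}\geq t,\qquad(q'|y')_{p'}=t.$$
Hence $(y|y')_{p'}\geq t-11$. Since $d(p',y)\leq t+9$, we get $d(y,y')\leq31$. If $u\geq H+9$, the two segments would thus cancel along length $H$. This proves the claim.

By (\ref{corners}), $(q_{i+1}|p_{i+2})_{p_{i+1}}\geq|\tau_{i+1}|-4>H+10$. With the claim, this gives $(p_i|p_{i+2})_{p_{i+1}}\leq H+10$. Also
$$d(p_i,p_{i+1})\geq|\tau_i|-8>2H+22.$$
Lemma \ref{basic}(2) now yields $d(p_1,y_K)\geq\sum|\tau_i|-(2H+30)m$. Subtracting $\gamma_0$, we obtain $d(y_0,y_K)\geq\Phi$.
\end{proof}

\section{Ladders}\label{ladders}

In this section we show that two parts of a taut path cannot cancel along a definite proportion of their length. We first need to know that a path spends enough time near the geodesic joining its ends.

\begin{lemma}\label{track}
Let $x_a,\dots,x_b$ be points of a $1$-hyperbolic space with $d(x_i,x_{i+1})\leq1$. Let $\sigma:[0,l]\to X$ be a geodesic from $x_a$ to $x_b$. There is a non-decreasing function $i:[0,l]\to\{a,\dots,b\}$ such that $i(t+1)>i(t)$ for $t\leq l-1$, and
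$$d(x_{i(t)},\sigma(t))\leq i(t+2)-i(t)+4\qquad(t\leq l-2).$$
\end{lemma}

\begin{proof}
Put $p=x_a$, $q=x_b$ and $\pi(x)=(x|q)_p$. The function $\pi$ is $1$-Lipschitz, with $\pi(p)=0$ and $\pi(q)=l$. Let $i(t)$ be the first index with $\pi(x_{i(t)})\geq t$. Then $\pi(x_{i(t)})<t+1$, so $i(t+1)>i(t)$.

Put $x=x_{i(t)}$, $y=x_{i(t+2)}$ and $h=(p|q)_x$. As $\pi(y)>\pi(x)+1$, hyperbolicity gives $(x|y)_p\leq\pi(x)+1$. We have $d(p,x)=\pi(x)+h$ and $d(p,y)\geq\pi(y)$. Therefore
$$i(t+2)-i(t)\geq d(x,y)\geq h+\pi(y)-\pi(x)-2\geq h-1.$$
Finally, $d(x,\sigma(t))\leq h+3$ by Lemma \ref{basic}(1).
\end{proof}

\begin{lemma}\label{ladder}
Given $\eps>0$, $\kappa$ and $N$, there is $L_0=L_0(G,S,\eps,\kappa,N)$ with the following property. Consider a normalised $\kappa$-small action and an $N$-taut path $(g_i)$, and put $x_i=g_io$. Let $L\geq L_0$, and let $a_0<a_1\leq a_2<a_3$ satisfy $a_1-a_0\leq L$ and $a_3-a_2\leq L$. Then $[x_{a_0},x_{a_1}]$ and $[x_{a_2},x_{a_3}]$ do not cancel along length $\lceil\eps L\rceil$.
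\end{lemma}

\begin{proof}
Suppose that they cancel along length $H=\lceil\eps L\rceil$, with subsegments $\tau$ and $\tau'$. The constants below depend only on $G,S,\eps,\kappa,N$. We shall reach a contradiction when $L$ is large in terms of them.

Apply Lemma \ref{track} to the first piece of the path, and to the second piece traversed backwards. For the integers $0\leq t\leq H$ we obtain strictly increasing indices $i(t)\in[a_0,a_1]$ and strictly decreasing indices $j(t)\in[a_2,a_3]$. The function
$$w(t)=\big(i(t)-i(0)\big)+\big(j(0)-j(t)\big)$$
is increasing and at most $2L$. For $t\leq H-2$, both $x_{i(t)}$ and $x_{j(t)}$ lie within $w(t+2)-w(t)+35$ of $\tau(t)$. The rungs of our ladder are the elements
$$e_t=g_{i(t)}^{-1}g_{j(t)}.$$
By tautness, each element of $G$ equals $e_t$ for fewer than $N$ values of $t$.

Set $r=32/\eps+35$ and $m=\lceil(4\kappa+30)r\rceil$. Call $t\leq H-m-2$ {\em regular} if
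\begin{gather*}
w(t+2)-w(t)\leq32/\eps,\qquad w(t+m+2)-w(t+m)\leq32/\eps,\\
w(t+m)-w(t)\leq16m/\eps.
\end{gather*}
For every $k$ we have $\sum_t(w(t+k)-w(t))\leq2kL$. So each condition fails for at most $H/8$ values of $t$, and at least $H/2$ values are regular when $L$ is large.

For regular $t$, the points $x_{i(t)},x_{j(t)}$ lie within $r$ of $\tau(t)$, and $x_{i(t+m)},x_{j(t+m)}$ lie within $r$ of $\tau(t+m)$. Moreover the elements
$$u_t=g_{i(t)}^{-1}g_{i(t+m)},\qquad v_t=g_{j(t)}^{-1}g_{j(t+m)}$$
have word length at most $16m/\eps$. By the pigeonhole principle, there are a constant $c>0$ and regular values $t_1<\dots<t_n$, with $n\geq cL$, such that:
\begin{itemize}
\item $(u_{t_k},v_{t_k})=(u,v)$ is independent of $k$;
\item the elements $e_{t_k}$ are pairwise distinct;
\item $t_{k+1}-t_k\geq m$.
\end{itemize}

\begin{cl}\label{inE}
All the elements $e_{t_k}e_{t_l}^{-1}$ lie in $A(o,uo;4r)$.
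\end{cl}

For $t=t_k$ we have
$$d(o,e_to)=d(x_{i(t)},x_{j(t)})\leq2r,\qquad d(uo,e_tvo)=d(x_{i(t+m)},x_{j(t+m)})\leq2r.$$
The claim follows by the triangle inequality.

Now $d(o,uo)\geq m-2r\geq4\kappa r$, and $A(o,uo;4r)$ has at least $n>\kappa$ elements. It therefore lies in a subgroup $E$ as in the definition of a $\kappa$-small action.

We use recurrence a second time. Put
$$b_k=g_{i(t_k)}^{-1}g_{i(t_{k+1})},\qquad b'_k=g_{j(t_k)}^{-1}g_{j(t_{k+1})},$$
so that $e_{t_{k+1}}=b_k^{-1}e_{t_k}b'_k$. Since $\sum(|b_k|+|b'_k|)\leq2L$, at least $n/2$ indices $k$ satisfy $|b_k|+|b'_k|\leq8/c$. When $L$ is large, more than $N_0$ of these give the same pair $(b_k,b'_k)=(b,b')$. For two such indices $k,l$,
$$b^{-1}\big(e_{t_k}e_{t_l}^{-1}\big)b=e_{t_{k+1}}e_{t_{l+1}}^{-1}.$$
By Claim \ref{inE}, the group $E\cap bEb^{-1}$ has more than $N_0$ elements. It is therefore infinite, and $b\in E$.

\begin{cl}\label{lox}
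We have $\ell(b)\geq1$.
\end{cl}

Take $k$ with $b_k=b$. After translation by $g_{i(t_k)}$, the points $o,uo,bo,buo$ lie within $r$ of $\tau(t_k)$, $\tau(t_k+m)$, $\tau(t_{k+1})$ and $\tau(t_{k+1}+m)$ respectively. Hence
$$(o|buo)_{bo}\leq3r,\qquad(b^2o|buo)_{bo}=(bo|uo)_o\geq m-3r>3r+1.$$
Hyperbolicity gives $(o|b^2o)_{bo}\leq3r+1$. Since $d(o,bo)\geq m-2r$, Lemma \ref{basic}(2) applies to the orbit of $o$ under $b$. It gives $\ell(b)\geq m-8r-4\geq1$, as claimed.

Thus $E$ is virtually cyclic. Being almost malnormal, it is the commensurator of $\langle b\rangle$ in $G$. In particular the index $[E:\langle b\rangle]$ is determined by the element $b$ and not by the action. Since $|b|\leq8/c$, this index is at most a constant $I$.

If $h$ and $hb^p$ both move $o$ by at most $4r$, then $|p|\leq d(o,b^po)\leq8r$ by Claim \ref{lox}. So at most $(16r+1)I$ elements of $E$ move $o$ by at most $4r$. Claim \ref{inE} provides $cL$ of them. This is a contradiction for large $L$.
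\end{proof}

We can now prove the additivity estimate.

\begin{prop}\label{additive}
Given $\eps>0$, $\kappa$ and $N$, the following holds for all sufficiently large $L$. For every normalised $\kappa$-small action, every $N$-taut path $(g_i)$, and all indices $n_0<\dots<n_K$ with $n_k-n_{k-1}\leq L$,
$$0\leq\sum_{k=1}^Kd(g_{n_{k-1}}o,g_{n_k}o)-d(g_{n_0}o,g_{n_K}o)\leq\eps KL.$$
\end{prop}

\begin{proof}
By Lemma \ref{ladder}, no two of the segments $[g_{n_{k-1}}o,g_{n_k}o]$ cancel along length $H=\lceil\eps L/7\rceil$. Apply Lemma \ref{polygon}, and note that $6H+100\leq\eps L$ for large $L$.
\end{proof}

\section{Averaging along the flow}\label{flow}

We treat currents and laminations together. Let a group $\Gamma$ act freely, properly, cocompactly and isometrically on a proper metric space $Z$. Suppose that the action commutes with a continuous flow $\varphi_t$ satisfying $d(\varphi_sv,\varphi_tv)=|s-t|$. Let $\iota:\Gamma\to G$ be a homomorphism, and fix a compact set $B$ with $\Gamma B=Z$.

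A {\em coding} of $v\in Z$ is a sequence $g_i=\iota(\gamma_i)$, where $\varphi_iv\in\gamma_iB$ for all $i\in\mathbb Z$. After enlarging $S$, every coding is a path. We note that
\begin{equation}\label{time}
\gamma_i^{-1}\gamma_j=\gamma_{i'}^{-1}\gamma_{j'}\quad\Longrightarrow\quad\big||j-i|-|j'-i'|\big|\leq2\,\mathrm{diam}\,B.
\end{equation}
In particular, if $\iota$ is injective, all codings are $N$-taut for a fixed $N$.

\begin{lemma}\label{average}
Let $\ell\in\LL_0(G)$, and let $N$ and $\eps>0$ be given. There is a continuous function $F$ on $Z/\Gamma$ such that
$$\Big|\ell(\iota\gamma)-\int_0^TF(\varphi_sv)\,ds\Big|\leq\eps T$$
whenever $\gamma v=\varphi_Tv$, $T>0$, and $v$ has an $N$-taut coding.
\end{lemma}

\begin{proof}
By Proposition \ref{examples} and rescaling, we may assume that $\ell$ comes from a normalised $\kappa$-small action. Choose a continuous compactly supported function $\chi\geq0$ on $Z$ with $\sum_{\alpha\in\Gamma}\chi(\alpha^{-1}v)=1$ for all $v$. For a large integer $L$, put
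$$F(v)=\frac1L\sum_{\alpha,\alpha'\in\Gamma}\chi(\alpha^{-1}v)\,\chi(\alpha'^{-1}\varphi_Lv)\,d(\iota(\alpha)o,\iota(\alpha')o).$$
This function is continuous and $\Gamma$-invariant.

Let $(g_i)$ be the given coding, and put $x_i=g_io$. There is $C$, independent of $L$ and $v$, such that $|LF(\varphi_sv)-d(x_i,x_{i+L})|\leq C$ for $i\leq s<i+1$. So $\int_0^{KL}F(\varphi_sv)\,ds$ differs by at most $CK$ from
$$\frac1L\sum_{i=0}^{L-1}\sum_{k=0}^{K-1}d(x_{i+kL},x_{i+(k+1)L}).$$
By Proposition \ref{additive}, each inner sum differs from $d(x_0,x_{KL})$ by at most $\frac12\eps KL+2L$.

Divide by $KL$ and let $K\to\infty$. The integral tends to the mean of $F$ on the closed orbit, and $d(x_0,x_{KL})/KL$ tends to $\ell(\iota\gamma)/T$. The lemma follows once $C/L\leq\eps/2$.
\end{proof}

For a component $\Sigma$ of $\partial M$ of genus at least two, fix a hyperbolic metric. We take $Z=T^1\bh^2$, $\Gamma=\pi_1(\Sigma)$ and $G=\pi_1(M)$. Let $B$ be the set of unit vectors based in a compact convex fundamental polygon $\Delta$. Here $\iota$ need not be injective. Its place is taken by the disc construction at the end of \cite[Section 6]{KLO}, in the following form.

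\begin{lemma}\label{taut}
Every point of $\mathcal O(M)$ has a neighbourhood $U$ and an integer $N$ such that the closed geodesics of all weighted multi-curves in $U$ have $N$-taut codings.
\end{lemma}

\begin{proof}
Choose $U$ and $\eta>0$ so that the laminations in $U$ have bounded length and have intersection number greater than $3\eta$ with every meridian. Let $\lambda\in U$ be a weighted multi-curve.

The preimage of $\lambda$ meets $\Delta$ in disjoint chords, whose total weight is bounded in terms of $U$. Sort the chords into parallel families according to the pair of sides which they join. A chord through a vertex forms a family by itself. Divide each family into groups of consecutive chords, each group being either a single chord or of total weight at most $\eta$. We can do this so that any two adjacent groups together weigh more than $\eta$. The number of groups is then at most a constant $Q$ independent of $\lambda$.

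Consider a coding $\iota(\gamma_i)$ of an oriented component $c$ of $\lambda$. To each index $i$ we attach the group containing the base point of $\gamma_i^{-1}\varphi_iv$. Suppose that $N$ nested intervals give the same element of $G$, where $N>Q^2(\mathrm{diam}\,B+2)$. Then two of them, $[i,j]\supset[i',j']$, have the following properties: $i$ and $i'$ have the same group, $j$ and $j'$ have the same group, and the lengths of the intervals differ by more than $2\,\mathrm{diam}\,B$.

Form a loop by following $c$ from time $i$ to time $j$, crossing $\Delta$ to the point of time $j'$, following $c$ backwards to time $i'$, and crossing $\Delta$ to the starting point. It represents
$$(\gamma_i^{-1}\gamma_j)(\gamma_{i'}^{-1}\gamma_{j'})^{-1}.$$
This element is trivial in $\pi_1(M)$, and it is non-trivial in $\pi_1(\Sigma)$ by (\ref{time}).

Push the two long parts of the loop slightly to the left of $c$. Each of the two short parts can be chosen to cross only chords of its own group, at most once each. If the group is a single chord, it need not cross any. The loop thus crosses $\lambda$ with total weight at most $2\eta$. By Lemma \ref{loop}, some meridian has intersection number less than $3\eta$ with $\lambda$. This is a contradiction.
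\end{proof}

\section{Conclusion}\label{conclusion}

We now prove the theorems of the introduction. Each function in $\LL(G)$ is bounded by a multiple of $\|\cdot\|$, by Theorem A. We compare two of them by
$$\dist(f,f')=\sup_{\|g\|>0}\frac{|f(g)-f'(g)|}{\|g\|}.$$

\begin{proof}[Proof of Theorem \ref{uniform}]
We first show that the length functions of normalised $\kappa$-small actions form a totally bounded set for $\dist$. Given $\eps$, choose $L\geq1/\eps$ as in Proposition \ref{additive} with $N=2$.

Consider two such actions, with displacement functions $\Psi(g)=d(o,go)$ and $\Psi'$, and length functions $\ell$ and $\ell'$. Suppose that $|\Psi-\Psi'|\leq1$ on the ball of radius $L$ in $G$. Cut a geodesic word for $g^k$ into $K=\lceil|g^k|/L\rceil$ blocks of length at most $L$. Proposition \ref{additive} gives
$$|\Psi(g^k)-\Psi'(g^k)|\leq K(\eps L+1).$$
Dividing by $k$ and letting $k\to\infty$, we get $\dist(\ell,\ell')\leq2\eps$. On the finite ball of radius $L$, every $\Psi$ takes its values in $[0,L]$. Total boundedness follows.

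For $C>0$, let $\LL_C$ be the set of $f\in\LL_0(G)$ with $f<C$ on $S\cup S^2$. Write such an $f$ as $t\ell$, with $t\leq1$. All our spaces are $\delta$-hyperbolic for one $\delta$. By Theorem A, there is a base point which the generators move by at most
$$\Lambda=\max_{S\cup S^2}\ell+(K_0+1)\delta+1.$$
Dividing the metric by $\Lambda$ gives a normalised action, which is $\kappa$-small by Proposition \ref{examples}. The function $f$ is $t\Lambda$ times its length function, and $t\Lambda$ is bounded in terms of $C$.

Hence $\LL_C$ is totally bounded, and its $\dist$-closure is compact. On this compact set the topology of $\dist$ agrees with that of pointwise convergence, so the set is also the pointwise closure of $\LL_C$. A pointwise convergent sequence in $\LL(G)$ lies in this closure for some $C$. It therefore converges for $\dist$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
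We use the flow space of Section \ref{currents}, with $\Gamma=G$, and write $|\hat\mu|$ for the total mass of $\hat\mu$. All codings are $N$-taut for a fixed $N$.

Let $f\in\LL_0(G)$. Lemma \ref{average} gives continuous functions $F_\eps$ such that
$$\Big|f(g)-\int F_\eps\,d\hat\eta_g\Big|\leq\eps|\hat\eta_g|\qquad(g\neq1).$$
Since the multiples of the $\eta_g$ are dense,
$$\Big|\int F_\eps\,d\hat\mu-\int F_{\eps'}\,d\hat\mu\Big|\leq(\eps+\eps')|\hat\mu|$$
for every current $\mu$. So these functionals converge locally uniformly as $\eps\to0$. The limit $f(\mu)$ is continuous, linear and non-negative, and it extends $f$.

There is $C$ with $\|g\|\leq C|\hat\eta_g|$ for all $g\neq1$. By density again,
\begin{equation}\label{lipschitz}
|f(\mu)-f'(\mu)|\leq C\,\dist(f,f')\,|\hat\mu|.
\end{equation}
By Theorem \ref{uniform}, $\LL_0(G)$ is $\dist$-dense in $\LL(G)$. Hence the extension exists for every $f\in\LL(G)$, and (\ref{lipschitz}) still holds.

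Suppose that $f_n\to f$ and $\mu_n\to\mu$. Then
$$|f_n(\mu_n)-f(\mu)|\leq C\,\dist(f_n,f)\,|\hat\mu_n|+|f(\mu_n)-f(\mu)|.$$
The right-hand side tends to zero by Theorem \ref{uniform}. Uniqueness follows from density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
Let $\mu_0$ be the sum of the $\eta_g$ over the non-trivial $g\in S\cup S^2$. It is binding, since by Serre's lemma an action on an $\br$-tree has a global fixed point when all these elements are elliptic. For every current $\mu$ and $t>0$, the current $\mu+t\mu_0$ is binding by linearity. This proves density.

The other assertions rest on the following observation. Let $\mu_n\to\mu$, and let $\ell_n$ be length functions with $M_n=\ell_n(\mu_0)>0$. Assume that either they are all of type (b), or they are of types (a) or (c) and $M_n\to\infty$. By Theorem A, a subsequence of $\ell_n/M_n$ converges pointwise, and the limit $f$ is non-zero. By Theorem B, $f$ comes from a small action without a global fixed point. By Theorem \ref{main},
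$$\ell_n(\mu_n)/M_n\longrightarrow f(\mu)$$
along this subsequence. If $\mu$ is binding, the limit is positive.

If each $\mu_n$ fails to be binding, we can choose $\ell_n$ of type (b) with $\ell_n(\mu_n)=0$. Then $\mu$ is not binding either. This proves openness.

For (i), take $\ell_n=\ell_{\rho_n}$. The observation shows that $M_n$ is bounded. By Theorem A, after conjugation the generators move a fixed point of $X$ by a bounded amount. So a subsequence converges to a representation $\rho$. It is discrete and faithful by the Zassenhaus lemma \cite[Lemma 1.1]{GM}. Along the subsequence $\ell_{\rho_n}\to\ell_\rho$ pointwise, and Theorem \ref{main} gives $\ell_{\rho_n}(\mu_n)\to\ell_\rho(\mu)$.

For (ii), take $G'=G$, acting on its Cayley graph $Y$. Suppose that distinct elements $\psi_n\in\Out(G)$ and currents $\mu_n$ are such that all $\mu_n$ and $\psi_n\mu_n$ lie in one compact set of binding currents. We may assume that $\mu_n\to\mu$. The functions $\ell_n(g)=\|\psi_n(g)\|$ are of type (c), and $\ell_n(\mu_n)=\|\psi_n\mu_n\|$ is bounded. On the other hand $M_n\to\infty$, since by Theorem A a bound on $M_n$ leaves only finitely many outer automorphisms. This contradicts the observation.
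\end{proof}

\begin{proof}[Proof of Theorem \ref{compressible}]
A measured lamination $\lambda$ determines a flow-invariant measure $\hat\lambda$ on the unit tangent bundle of $\partial M$. It depends continuously on $\lambda$, and its mass is the hyperbolic length of $\lambda$.

Let $U$ be a neighbourhood given by Lemma \ref{taut}, and let $f\in\LL_0(\pi_1(M))$. Applying Lemma \ref{average} on each boundary component, we obtain continuous functions $F_\eps$ with
$$\Big|f(\lambda)-\int F_\eps\,d\hat\lambda\Big|\leq\eps|\hat\lambda|$$
for all weighted multi-curves $\lambda\in U$. These are dense in $U$, so $f$ extends continuously to $U$. The local extensions agree, and give a continuous function on $\mathcal O(M)$.

The stable word length in $\pi_1(M)$ of a curve on $\partial M$ is at most a constant times its hyperbolic length. Hence (\ref{lipschitz}) holds with $\lambda$ in place of $\mu$. Theorem \ref{uniform} now gives the extension for all $f\in\LL(\pi_1(M))$ and its joint continuity, exactly as in the proof of Theorem \ref{main}.
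\end{proof}

\section{Appendix}

We include a proof of Lemma \ref{loop} for the reader's convenience. It uses the classical exchange argument for minimisers; compare \cite{MY}.

\begin{proof}[Proof of Lemma \ref{loop}]
Let $\Sigma$ be the boundary component containing the given loop. Choose a Riemannian metric on $\Sigma$ in which each component of $\lambda$ has an annular neighbourhood of width equal to its weight, and which is very small in all other directions and places. We can arrange that the given loop has length less than $\eta$. Every closed curve $m$ has length at least $i(m,\lambda)$.

Let $\hat\Sigma$ be a component of the preimage of $\Sigma$ in the universal cover of $M$. It is not simply connected, and its deck group acts cocompactly. So it has a shortest essential loop $c$, of length less than $\eta$. This loop is a simple closed geodesic, since otherwise it would split into two shorter loops, one of them essential.

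Suppose that a translate $c'\neq c$ meets $c$. Closed curves on the boundary of a simply connected $3$-manifold have algebraic intersection number zero, so $c$ and $c'$ have two common points. Let $\alpha\subset c$ and $\alpha'\subset c'$ be the shorter arcs between these points, and say $|\alpha'|\leq|\alpha|$. The loop $\alpha\cup\alpha'$ has corners and is no longer than $c$, so it is inessential. Replacing $\alpha$ by $\alpha'$ in $c$ then gives an essential loop with corners which is no longer than $c$. This is impossible.

No non-trivial deck transformation preserves $c$, because $\pi_1(M)$ is torsion-free. Thus $c$ projects injectively to an essential simple closed curve $m$ which is null-homotopic in $M$. By Dehn's lemma $m$ is a meridian, and $i(m,\lambda)<\eta$.
\end{proof}

\end{document}
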